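\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal G}
\newcommand{\RR}{\mathcal R}
\newcommand{\UU}{\mathcal U}
\newcommand{\As}{\mathcal A}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Control by a Rotating Sphere]{Global Approximate Controllability of the 3-D Navier-Stokes Equations Using the Rotation of a Rigid Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a viscous incompressible fluid in a closed three-dimensional container with no-slip walls. The only control is the angular velocity of a rigid sphere which turns about its fixed center. We prove that this system is globally approximately controllable, in any time and by strong solutions, if and only if the fluid domain is not symmetric with respect to the center of the sphere. In a symmetric domain, the states reachable from rest are dense among those which share the symmetry. The proof uses oscillating boundary layers to reproduce the effect of arbitrary boundary velocities, including blowing and suction.
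\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $\Omega\subset\R^3$ be a bounded connected open set with $C^\infty$ boundary $\Gamma$. We assume that one connected component $S$ of $\Gamma$ is a sphere centered at the origin, and we set $W=\Gamma\setminus S$. The main example is a container of arbitrary shape in which a solid ball is immersed. The sphere may also be the outer wall, and $W$ may be empty or disconnected. The sphere turns about its center with angular velocity $\omega(t)\in\R^3$, and the walls $W$ are at rest. The velocity $u$ and the pressure $p$ satisfy
\begin{equation}\label{eq:NS}
\begin{aligned}
&\partial_tu+(u\cdot\nabla)u-\nu\Delta u+\nabla p=0,\quad \dv u=0&&\text{in }(0,T)\times\Omega,\\
&u=\omega(t)\times x&&\text{on }(0,T)\times S,\\
&u=0&&\text{on }(0,T)\times W,\\
&u(0,\cdot)=u_0&&\text{in }\Omega,
\end{aligned}
\end{equation}
where $\nu>0$. There is no body force, no fluid crosses the boundary, and the domain does not move. The control consists of three scalar functions of time. We denote by $V$ the space of divergence free fields in $H^1_0(\Omega)^3$.

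\begin{defin}
We call \eqref{eq:NS} approximately controllable at time $T>0$ if, for all $u_0,u_1\in V$ and $\eta>0$, there is $\omega\in C_c^\infty((0,T);\R^3)$ for which \eqref{eq:NS} has a strong solution on $[0,T]$ with $\|u(T)-u_1\|_{H^1}<\eta$.
\end{defin}

Our aim is to find all the domains with this property. There is one evident obstruction. Call a vector field \emph{odd} if $v(-x)=-v(x)$, and \emph{even} if $v(-x)=v(x)$. The field $\omega\times x$ is odd. If $\Omega=-\Omega$, then $-u(t,-x)$ solves the equations with the same control as $u$. By uniqueness,
\begin{equation}\label{eq:obst}
\Omega=-\Omega\ \text{ and }\ u_0\text{ odd}\quad\Longrightarrow\quad u(T)\text{ odd}.
\end{equation}

The main result of this paper (Theorem \ref{thmain} in Section \ref{sec3}) is that there is no other obstruction. \emph{For every $T>0$ and $\nu>0$, system \eqref{eq:NS} is approximately controllable at time $T$ if and only if $\Omega\ne-\Omega$. If $\Omega=-\Omega$, every odd state can be steered arbitrarily close to every other odd state.} The data may be arbitrarily large, the ball may be arbitrarily small, and no genericity assumption is made on the container.

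The mechanism is nonlinear. For instance, in a ball or between two concentric spheres, the solution of the Stokes system starting from rest has the form $c(t,|x|)\times x$, so that infinitely many odd directions are missing. We have found no published global controllability result for the Navier-Stokes equations with no-slip walls which uses finitely many inputs, or in which the actuator is a rigid body.

The proof enlarges the space of boundary controls step by step, without changing the closure of the reachable set. A wall which oscillates rapidly acts on the bulk of the fluid like a wall which slides with a velocity quadratic in the amplitude. Such a term usually has a fixed sign. On a sphere, rotational symmetry provides both signs, and the rigid rotations generate all odd tangential fields. Short traveling waves then turn tangential velocities into normal ones. These create potential flows, which depend on the shape of the whole container. If the container is not symmetric, we use them to produce even fields on $S$; this is the most delicate step. Finally, the control is transferred to $W$, and we are reduced to a problem with controls on the whole boundary.

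Reducing the number of controls is a long-standing theme for these equations. Chowdhury, Mitra and Renardy \cite{CMR} proved that the normal velocity on one wall suffices for null controllability of the Stokes system in a periodic channel, apart from an infinite-dimensional space of shear flows. Chowdhury and Ervedoza \cite{CE} stabilized these missing directions by means of the nonlinear term. Coron and Lissy \cite{CL} obtained local null controllability in three dimensions with a force having only one nonzero component.

Global controllability, a problem raised by J.-L. Lions, was proved for Navier slip conditions by Coron, Marbach and Sueur \cite{CMS}. For no-slip walls it was recently established by Huang, Liu and Zhuo \cite{HLZ} and by Liao, L\"u, Wang and Zhang \cite{LLWZ}. In \cite{LLWZ} a normal velocity on an open part of the boundary is enough. Huang, Liu, Zhang and Zhuo \cite{HLZZ} allow any prescribed direction, including a tangential one. These papers also give exact controllability to trajectories. In all of them the control is an arbitrary function of both space and time on the control region.

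Finitely many inputs were considered by Agrachev and Sarychev \cite{AS} and Shirikyan \cite{Sh} on tori, and by Phan and Rodrigues \cite{PR} in a box with slip conditions. There the forces act on the whole domain. Agrachev \cite[Problem VII]{Ag} asked whether a control which is both finite-dimensional and localized can suffice, and also raised the question for other boundary conditions. For results on the torus, see \cite{NR,FD}. Our theorem answers a boundary version of this question with an explicit actuator which does not depend on $\nu$. In controllability results for a viscous fluid coupled to a rigid body, such as \cite{BG}, the control acts in the fluid. Here it acts only on the body.

We use several ideas from these works. The enlargement of the control space follows \cite{AS}. The slip induced by an oscillating layer is the classical steady streaming, see \cite{Ny}, and \cite{RSS} for a rotating sphere. Formula \eqref{eq:Q}, its use on an uncontrolled wall, layers with a normal velocity of order $\eps^{-1/2}$, and a low-frequency correction in the stability estimate all appear in \cite{LLWZ}. An effective normal flux is obtained from tangential controls in \cite{HLZZ} by a cubic interaction, whereas ours is quadratic. We prove the versions that we need. The new points are the saturation on the sphere and the breaking of the symmetry (Lemmas \ref{lemsphere}--\ref{lembreak}), together with a framework in which the layers can be nested.

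We obtain neither exact null controllability nor a bound on the cost of the control. These questions are left open, as is the description of the reachable set when $\Omega=-\Omega$ and $u_0$ is not odd.

The plan is the following. In Section \ref{sec2}, we set up the function spaces, prove a stability lemma and construct three kinds of boundary layers. In Section \ref{sec3}, we state the main theorem, treat controls on the whole boundary, and use the layers to reduce the theorem to that case.

\section{Boundary layer analysis of the Navier-Stokes system}\label{sec2}

In this section we identify boundary velocities whose effect can be reproduced by rapidly oscillating ones. By scaling, we assume that $\nu=1$ and that $S$ has radius one.

\subsection{Functional framework}
Let $d$ be the distance to $\Gamma$. Near $\Gamma$, let $n=\nabla d$ be the \emph{inward} normal and $\pi$ the projection onto $\Gamma$. We write $\nabla_\Gamma$, $\dv_\Gamma$ and $\nabla_XY$ for the surface gradient, divergence and covariant derivative. Let $H$ be the closure of $V$ in $L^2$, let $\|v\|_V=\|\nabla v\|_{L^2}$, and let $A:V\to V'$ be the positive Stokes operator. For divergence free fields we set
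$$B(v,w)=\dv(v\otimes w+w\otimes v),\qquad \mathcal N(v)=\partial_tv-\Delta v+\tfrac12B(v,v).$$
These expressions are regarded as elements of $V'$, so that gradients are discarded.

Let $\mathcal Z$ be the space of divergence free fields in $L^2(0,T;H^2)\cap H^1(0,T;L^2)$. A \emph{strong solution} is a field $u\in\mathcal Z$ with $\mathcal N(u)=0$.

Let $E$ be the space of smooth vector fields on $\Gamma$ with zero flux through each component of $\Gamma$, with the $C^\infty$ topology. We use the following closed subspaces:
\begin{itemize}
\item $E_{\rm rot}$, the fields equal to $\omega\times x$ on $S$ for some $\omega\in\R^3$, and zero on $W$;
\item $E^o_S$, the fields which are odd on $S$ and zero on $W$;
\item $E^o$, the odd fields, when $\Omega=-\Omega$.
\end{itemize}
For a closed subspace $F\subset E$, put $\G(F)=C_c^\infty((0,T);F)$.

We fix $T>0$ and $u_0\in V$. A control $g\in\G(E)$ is \emph{regular} if there is a strong solution on $[0,T]$ with $u(0)=u_0$ and $u|_\Gamma=g$. We then write $\Phi(g)=u(T)\in V$, and we define
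$$\RR(F)=\text{the closure in $V$ of }\{\Phi(g):\ g\in\G(F)\text{ regular}\}.$$

\begin{lemma}\label{lemstd}
\begin{enumerate}
\item A strong solution is determined by its initial and boundary values. If $u(0)\in V$ and $u|_\Gamma\in\G(E)$, a weak solution in $L^6(0,T;H^1)$ is strong, and it is smooth for $t>0$.
\item If $\tilde u\in\mathcal Z$ is close enough to a strong solution $u$, there is a strong solution with the initial and boundary values of $\tilde u$, at distance $O(\|\tilde u-u\|_{\mathcal Z})$ from $u$. In particular, for the norm of $C^3([0,T]\times\Gamma)$, the regular controls form an open set on which $\Phi$ is continuous.
\item Let $u$ be a strong solution with zero flux through each component of $\Gamma$, with $u(0)=u_0$ and $u(T)\in V$. Then $u(T)\in\RR(E)$. If $\Omega=-\Omega$ and $u$ is odd, then $u(T)\in\RR(E^o)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item 1 is classical, see \cite{Te}. Item 2 follows from the implicit function theorem. For item 3, subtract from $u$ a field of $\mathcal Z$ with zero trace and the same values at $t=0$ and $t=T$. The difference is a limit in $\mathcal Z$ of smooth divergence free fields with zero fluxes and compact support in time. Apply item 2, taking odd parts in the odd case.
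\end{proof}

From now on, $F_*$ is one of the spaces $E$, $E^o_S$, $E^o$, and $F$ is a closed subspace of $F_*$.

\begin{defin}\label{defgen}
A field $Z\in F_*$ is \emph{generated by $F$} (in $F_*$) if the following holds. Whenever $g\in\G(F_*)$, $\alpha\in C_c^\infty((0,T);\R)$ and $g+\alpha^2Z$ is regular, there are $f_j\in\G(F)$ such that $g+f_j$ is regular and $\Phi(g+f_j)\to\Phi(g+\alpha^2Z)$ in $V$.
\end{defin}

It is enough to check this for $\sup|\alpha|\le\delta$, with some $\delta>0$ independent of $g$. Indeed, $\alpha^2Z$ is the sum of $N$ copies of $(\alpha/\sqrt N)^2Z$, which can be replaced one after the other.

\begin{lemma}\label{lemcone}
Let $K$ be the set of fields generated by $F$, and let $L=K\cap(-K)$. Then $K$ is a closed convex cone, and $L$ is a closed subspace containing $F$. Every field generated by $L$ belongs to $K$, and $\RR(L)=\RR(F)$.
\end{lemma}
\begin{proof}
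Clearly $F\subset K$. Successive replacement shows that $K$ is a convex cone, and it is closed by Lemma \ref{lemstd}. Now let $g\in\G(F_*)$ and $f\in\G(L)$, with $g+f$ regular. We approximate $f$ in $C^3$ by a finite sum of terms $\beta(t)Z$, with $\beta\in C_c^\infty(0,T)$ and $Z\in L$. If $\beta_0\in C_c^\infty(0,T)$ equals one on the support of $\beta$, then
\begin{equation}\label{eq:squares}
\beta Z=\tfrac14(\beta_0+\beta)^2Z+\tfrac14(\beta_0-\beta)^2(-Z).
\end{equation}
Replacing these terms one at a time, we see that $\Phi(g+f)$ is a limit of states $\Phi(g+f_j)$ with $f_j\in\G(F)$. This gives the last two assertions.
\end{proof}

\subsection{Stability of oscillating approximate solutions}
Throughout, $\eps\to0$ and $\tau=t/\eps^2$.

\begin{lemma}\label{lemstab}
There is $\delta_0>0$, depending only on $\Omega$, with the following property. Let $u$ be the solution for a regular control $g$. Let $\Theta^\eps$ (complex) and $v^\eps$ (real) be smooth divergence free fields, and let $r^\eps\in\G(E)$, all vanishing for $t$ outside a fixed compact interval $I\subset(0,T)$. Put
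$$\theta^\eps=\eps^{-1}\re(e^{i\tau}\Theta^\eps),\qquad U^\eps=u+\theta^\eps+v^\eps,\qquad g^\eps=U^\eps|_\Gamma+r^\eps.$$
Assume that $g^\eps\in\G(E)$ and that
\begin{enumerate}
\item[(H1)] $\Theta^\eps\to\Theta$ in $C^1([0,T]\times\overline\Omega)$, where $\Theta$ is real and smooth, and $\sup_t\|\Theta(t)\|_{C^1}\le\delta_0$;
\item[(H2)] $|v^\eps|\le\delta_0/d+C_1$, with $C_1$ independent of $\eps$;
\item[(H3)] $\|r^\eps\|_{C^3}\,(1+\sup_t\|v^\eps\|_{L^2})\to0$;
\item[(H4)] $\mathcal N(U^\eps)-B(\theta^\eps,u)\to0$ in $L^\infty(0,T;V')$.
\end{enumerate}
Then $g^\eps$ is regular for small $\eps$, and $\Phi(g^\eps)\to\Phi(g)$ in $V$.
\end{lemma}
\begin{proof}
Here $C$ depends only on $\Omega$, and $o(1)$ is uniform in $t$. Let $\ell^\eps$ be the stationary Stokes extension of $r^\eps$, so that $\|\ell^\eps\|_{C^1([0,T]\times\overline\Omega)}\le C\|r^\eps\|_{C^3}$. Set $u^\flat=u+\ell^\eps$ and $a+i\tilde a=e^{i\tau}\Theta^\eps$. We look for a solution $U^\eps+\ell^\eps+w$, with $w(t)\in V$ and $w(0)=0$. By (H3) and (H4), the equation in $V'$ is
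\begin{equation}\label{eq:w}
w'+Aw+\eps^{-1}B(a,w+u^\flat)+B(u^\flat+v^\eps,w)+\tfrac12B(w,w)=o(1).
\end{equation}

We remove the large term by a change of unknown. Let $\Pi$ be the spectral projection of $A$ on $[0,\eps^{-2}]$, and let $\Lambda y=\eps\Pi B(\tilde a,y)$. We have
$$\|B(a,y)\|_H\le C\delta_0\|y\|_{H^1},\qquad\|B(a,y)\|_{V'}\le C\delta_0\|y\|_{L^2},$$
and the same holds for $\tilde a$. Hence $\Lambda\Pi$ has norm at most $C\delta_0$ on each of $V$, $H$ and $V'$. The field $B(a,u^\flat)$, and likewise $B(\tilde a,u^\flat)$, stays at distance $o(1)$ from a compact subset of $H$. On such a set, $\eps\|\Pi y\|_V$ and $\eps^{-1}\|(1-\Pi)y\|_{V'}$ tend to zero uniformly. Therefore $\Lambda u^\flat=o(1)$ in $V$, and
$$M=\eps^{-1}\big[(1-\Pi)B(a,w+u^\flat)+\Pi B(a,(1-\Pi)w)\big]$$
satisfies $\|M\|_{V'}\le C\delta_0\|w\|_V+o(1)$.

Put $\tilde w=(1+\Lambda\Pi)w+\Lambda u^\flat$. Since $\partial_t\tilde a-\eps^{-2}a$ is bounded, \eqref{eq:w} becomes
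\begin{multline*}
\tilde w'+(1+\Lambda\Pi)\big[Aw+M+B(u^\flat+v^\eps,w)+\tfrac12B(w,w)\big]\\
+\Pi B\big(\tilde a,\Pi B(a,\Pi w+u^\flat)\big)=o(1)(1+\|w\|_H),
\end{multline*}
where the right-hand side is affine in $w$. Because $\Theta$ is real,
$$\Pi B(\tilde a,\Pi B(a,u^\flat))=\tfrac12\sin(2\tau)\,G+o(1),\qquad G=B(\Theta,B(\Theta,u))\in C^1_c((0,T);V').$$
The operators $(2i\eps^{-2}+A)^{-1}:V'\to V$ are uniformly bounded and tend strongly to zero. Thus
$$w_*=\tfrac12\im\big[e^{2i\tau}(2i\eps^{-2}+A)^{-1}G\big]$$
is $o(1)$ in $V$, and $w_*'+Aw_*=\frac12\sin(2\tau)G+o(1)$. For $y=\tilde w+w_*$ we obtain
\begin{equation}\label{eq:y}
y'+Ay=P^\eps(t)y-\tfrac12(1+\Lambda\Pi)B(w,w)+o(1),\qquad y(0)=0,
\end{equation}
where $w=(1+\Lambda\Pi)^{-1}y+o(1)$ in $V$, and $P^\eps$ is linear. By (H2), Hardy's inequality, the bound on $u^\flat$ in $L^\infty(0,T;L^6)$ and interpolation,
$$\|P^\eps(t)y\|_{V'}\le C\delta_0\|y\|_V+C_2\|y\|_{V'},$$
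with $C_2$ independent of $\eps$.

A nonnegative self-adjoint operator on a Hilbert space has maximal $L^6$ regularity, with a universal constant \cite{dS}. We apply this to $A+\gamma$ on $V'$ and to $e^{-\gamma t}y$. For small $\delta_0$ and large $\gamma$, the term $P^\eps y$ is absorbed. So the solution operator of the linear part of \eqref{eq:y} is bounded, uniformly in $\eps$, from $L^6(0,T;V')$ to
$$\mathcal X=L^6(0,T;V)\cap W^{1,6}(0,T;V')\subset C([0,T];D(A^{1/4})).$$
The operator $(1+\Lambda\Pi)^{-1}$ is uniformly bounded on $D(A^{1/4})\subset L^3$, and $\|B(w_1,w_2)\|_{V'}\le C\|w_1\|_{L^3}\|w_2\|_V$. The contraction principle gives a solution of \eqref{eq:y} with $y\to0$ in $\mathcal X$.

By Lemma \ref{lemstd}, $g^\eps$ is regular. Since $w\to0$ in $L^6(0,T;V)$, every sequence $\eps\to0$ has a subsequence along which $w(t_0)\to0$ in $V$ at some time $t_0>\max I$. After $t_0$ the two controls agree, and continuous dependence gives $w(T)\to0$ in $V$.
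\end{proof}

\subsection{Stokes layers and effective tangential velocities}
We write $O_b(\eps^a)$ for a field bounded by $C\eps^ae^{-cd/\eps}$, with $c>0$. By Hardy's inequality, its norm in $V'$ is $O(\eps^{a+3/2})$. Thus a residual $O_b(\eps^{-1})$ is admissible in (H4).

A \emph{profile} is a smooth function $R(t,y,\tau,z)$, where $y\in\Gamma$ and $z\ge0$, which has compact support in $t\in(0,T)$, is a trigonometric polynomial in $\tau$, and decays exponentially in $z$ with all its derivatives. We denote its mean in $\tau$ by $\langle R\rangle$, and we put
$$[R]=\rho(d)\,R(t,\pi x,t/\eps^2,d/\eps),$$
where the cutoff $\rho$ equals one near zero. Let $\mu=e^{i\pi/4}$.

Let $R$ be a vector profile. Let $r(t,\cdot,\tau)$ be a trigonometric polynomial in $\tau$ of mean zero, with coefficients in $\G(E)$. We define the divergence free field
$$\UU(R,r)=\nabla\phi+\eps\curl\Big[n\times\int_z^\infty U\,dz'\Big].$$
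Here $\phi$ is harmonic in $\Omega$ with $\partial_n\phi=r\cdot n$, and $U$ is the unique tangential profile such that
$$(\partial_\tau-\partial_z^2)U=-R_{\tan},\qquad (U-\langle U\rangle)|_{z=0}=r-\nabla\phi|_\Gamma.$$
The mean of $U$ is determined by its decay at infinity. There is a profile $N$, with $N\cdot n=\dv_\Gamma\int_z^\infty U\,dz'$, such that
\begin{equation}\label{eq:trace}
\begin{aligned}
\UU&=\nabla\phi+[U]+\eps[N]+O_b(\eps^2),\\
\UU|_\Gamma&=r+\int_0^\infty z\langle R_{\tan}\rangle\,dz+\eps N|_{z=0}.
\end{aligned}
\end{equation}
Taylor's formula in $d=\eps z$ gives, modulo gradients,
\begin{equation}\label{eq:rules}
\begin{aligned}
(\partial_t-\Delta)\UU&=-\eps^{-2}[R]+\eps^{-1}[R']+O_b(1),\\
B(\UU,u)&=B(\nabla\phi,u)+\eps^{-1}[(u|_\Gamma\cdot n)\partial_zU]+O_b(1),\\
B(\UU_1,\UU_2)&=\eps^{-1}[(r_1\cdot n)\partial_zU_2+(r_2\cdot n)\partial_zU_1]+O_b(1).
\end{aligned}
\end{equation}
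Here $u$ is a fixed smooth field and $R'$ is a profile, of mean zero if $R=0$. In the first line, the normal part of $R$ comes from the gradient of $\eps^{-1}[\int_z^\infty R\cdot n]$. In the last line, we used that $B(\nabla\phi_1,\nabla\phi_2)$ is a gradient.

An oscillating boundary error $\eps^ar$, with $a\ge1$, is reduced to one of order $\eps^{a+1}$ by adding $\eps^a\UU(0,-r)$. After finitely many such \emph{closing terms}, the error is of order $\eps^7$, and hence $O(\eps)$ in $C^3$. In the expansions below, whose leading term has order at most $\eps^{-1}$, closing terms change the residual only by $O_b(\eps^{-1})+O(\eps)$, by \eqref{eq:rules}.

For a tangential field $X$, we define
\begin{equation}\label{eq:Q}
Q(X)=-\tfrac14\big(\nabla_XX+2X\dv_\Gamma X\big).
\end{equation}

\begin{lemma}\label{lemstream}
\begin{enumerate}
\item If $X\in F$ is tangential, then $Q(X)$ is generated by $F$.
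\item Let $F_*=E$ or $E^o$, and assume that $F$ contains all the fields of $F_*$ which vanish on $W$. Let $\phi\in C^\infty(\overline\Omega)$ be harmonic, with $\partial_n\phi=0$ on $W$, and even if $F_*=E^o$. Then $Q(\mathbf 1_W\nabla\phi)$ is generated by $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Let $u$ be the solution for $g+\alpha^2Q(X)$. We take
$$U^\eps=u+\eps^{-1}\UU_{-1}+\UU_0+\text{closing terms},$$
where $\UU_{-1}=\UU(0,\alpha X\cos\tau)$, $\UU_0=\UU(R,r_0)$ and $r_0=-N_{-1}|_{z=0}$. Thus $U_{-1}=\alpha Xc$, with $c=\re e^{i\tau-\mu z}$. We let $R$ be the sum of the other terms of order $\eps^{-2}$ in $\mathcal N(U^\eps)$. It does not involve $U_0$, because $X\cdot n=0$.

The terms of $R$ which are linear in $\UU_{-1}$ have mean zero. The oscillating normal velocity of order one in the layer is $(N_{-1}+r_0)\cdot n=-\alpha\dv_\Gamma X\int_0^zc$. Hence
$$\langle R_{\tan}\rangle=\alpha^2\langle c^2\rangle\nabla_XX-\alpha^2\Big\langle\partial_zc\int_0^zc\Big\rangle X\dv_\Gamma X.$$
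We have $\langle c^2\rangle=\frac12e^{-\sqrt2z}$ and $-\langle\partial_zc\int_0^zc\rangle=\frac12\re(ie^{-\mu z})$. Their integrals against $z\,dz$ are $\frac14$ and $\frac12$. Therefore $\int_0^\infty z\langle R_{\tan}\rangle dz=-\alpha^2Q(X)$, and \eqref{eq:trace} yields
$$U^\eps|_\Gamma=g+\eps^{-1}\alpha X\cos\tau+O(\eps)\quad\text{in }C^3.$$

Let $\theta^\eps$ be the potential part of $\eps^{-1}\UU_{-1}+\UU_0$, which contains only the first harmonic in $\tau$. Let $v^\eps=U^\eps-u-\theta^\eps$. Then (H1) holds with $\Theta=0$, and (H4) follows from \eqref{eq:rules}. Moreover,
$$|v^\eps|\le\sup|\alpha X|\,\eps^{-1}e^{-d/(\sqrt2\eps)}+C_1.$$
This gives (H2) if $\sup|\alpha|$ is small, independently of $g$. It also gives $\|v^\eps\|_{L^2}=O(\eps^{-1/2})$, and hence (H3). So Lemma \ref{lemstab} applies to $g^\eps=g+\eps^{-1}\alpha X\cos\tau$.

2. We repeat the construction with $\UU_{-1}=\UU(0,\alpha\cos\tau\,\mathbf 1_S\nabla\phi)$. Its potential part is $\alpha\cos\tau\nabla\phi$, and $U_{-1}=\alpha Xc$ with $X=-\mathbf 1_W\nabla\phi$. We take $r_0=-N_{-1}|_{z=0}$ on $W$ and $r_0\cdot n=0$ on $S$. This determines the potential $\phi_0$ of $\UU_0$, and we set $r_0=\nabla\phi_0$ on $S$. Then $U_{-1}$, $R$ and $U_0$ vanish on $S$. Hence the products $\partial_n\phi\,\partial_zU_{-1}$ and $\partial_n\phi\,\partial_zU_0$ in \eqref{eq:rules} are zero on all of $\Gamma$.

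On $W$, the interaction of $\nabla\phi$ with $U_{-1}$ adds to $R$ multiples of $c\cos\tau$ and $z\partial_zc\cos\tau$, with coefficients independent of $\tau$ and $z$. The integrals of their means against $z\,dz$ are multiples of $\re\mu^{-2}=0$. So the effective velocity is again $\alpha^2Q(X)$. Now (H1) holds with $\Theta=\alpha\nabla\phi$, for small $\sup|\alpha|$. Lemma \ref{lemstab} applies to
$$g^\eps=g+\mathbf 1_S(\eps^{-1}\alpha\cos\tau\nabla\phi+\nabla\phi_0).$$
If $\Omega=-\Omega$ and $\phi$ is even, then $\phi_0$ is even and the added control is odd.
\end{proof}

For a complex function $h$ of mean zero on $S$, let $\phi_h$ be the harmonic function of mean zero with $\partial_n\phi_h=h$ on $S$ and $\partial_n\phi_h=0$ on $W$. For a smooth complex field $Y$ on $S$ with zero flux, we define
\begin{equation}\label{eq:P}
P(Y)=\tfrac12\re\big(\mu^{-1}\,\overline h\,(Y-\nabla\phi_h)\big),\qquad h=Y\cdot n.
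\end{equation}
Fields on $S$ are extended by zero to $W$. We write $O(\lambda^{-\infty})$ for a family whose $C^m$ norms all decay faster than any power of $\lambda$.

\begin{lemma}\label{lemsuction}
Let $Y_\lambda$, $\lambda\in\mathbb N$, be such fields. Assume that each $C^m$ norm of $Y_\lambda$ grows at most polynomially, and that $P(Y_\lambda)=Z+O(\lambda^{-\infty})$. Let $g+\alpha^2Z$ be regular. Then there is $M>0$ such that, with $\eps=\lambda^{-M}$, the controls
$$g_\lambda=g+\eps^{-1/2}\alpha\re(e^{i\tau}Y_\lambda)+r_\lambda$$
are regular for large $\lambda$, and $\Phi(g_\lambda)\to\Phi(g+\alpha^2Z)$. Here $r_\lambda\in\G(E)$ is any family supported in a fixed compact subinterval of $(0,T)$, with $\|r_\lambda\|_{C^3}=O(\eps)$.
\end{lemma}
\begin{proof}
Let $u$ be the solution for $g+\alpha^2Z$, and let $r=\alpha\re(e^{i\tau}Y_\lambda)$. We take
$$U^\eps=u+\eps^{-1/2}\UU_-+\UU_0+\eps^{1/2}\UU_++\text{closing terms},$$
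where $\UU_-=\UU(0,r)$, $\UU_0=\UU(R_0,0)$, $\UU_+=\UU(R_+,-N_-|_{z=0})$ and
$$R_0=(r\cdot n)\partial_zU_-,\qquad R_+=R_-'+(u|_\Gamma\cdot n)\partial_zU_-+(r\cdot n)\partial_zU_0.$$
By \eqref{eq:rules}, the residuals of order $\eps^{-2}$ and $\eps^{-3/2}$ cancel. With $h=Y_\lambda\cdot n$, we have $U_-=\alpha\re\big(e^{i\tau-\mu z}(Y_\lambda-\nabla\phi_h)\big)$. Hence $\int_0^\infty z\langle R_0\rangle dz=-\alpha^2P(Y_\lambda)$.

Set $\Theta^\eps=\eps^{1/2}\alpha\nabla\phi_h$. All the constants in the expansions are bounded by a polynomial in finitely many $C^m$ norms of $Y_\lambda$. They are therefore $O(\lambda^k)$, with $k$ independent of $M$. It follows that $\|\Theta^\eps\|_{C^1}$, $\sup d|v^\eps|$ and the error in (H4) are $O(\eps^{1/2}\lambda^k)$. Also $\|v^\eps\|_{L^2}=O(\lambda^k)$, and
$$\|g_\lambda-U^\eps|_\Gamma\|_{C^3}=O(\eps^{1/2}\lambda^k)+O(\lambda^{-\infty}).$$
Lemma \ref{lemstab} applies with $\Theta=0$ as soon as $M>4k$.
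\end{proof}

\subsection{Short waves and effective normal velocities}
A traveling wave whose length is comparable to the thickness of the layer pumps fluid along the wall. The divergence of this flux acts as blowing and suction.

\begin{lemma}\label{lempump}
Let $\Gamma'=S$ or $W$. If $F$ contains every tangential field of $F_*$ supported in $\Gamma'$, then every normal field of $F_*$ supported in $\Gamma'$ is generated by $F$.
\end{lemma}
\begin{proof}
1. \emph{The linear cell problem.} Let $\sigma\in\R/2\pi\mathbb Z$, $z\ge0$ and $D=(\kappa\partial_\sigma,0,\partial_z)$. The parameter $\kappa$ ranges over a compact subinterval of $(0,\infty)$, and we fix $0<\beta<\frac12\min\kappa$. Let $\mathcal Y^s=e^{-\beta z}H^s$. In this proof, $\langle\cdot\rangle$ is the mean in $\sigma$. We construct an operator $\mathcal S$ such that $U=\mathcal SR$ satisfies
\begin{equation}\label{eq:cell}
\partial_\sigma U-(D\cdot D)U+Dp=R,\qquad D\cdot U=0,\qquad U_3|_{z=0}=0.
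\end{equation}
No condition is imposed on the tangential trace.

For the mean of $R$, we integrate from $z=\infty$, with $\langle U_3\rangle=0$. We extend the rest of $R$ to $z\in\R$ by an operator which is bounded in all the weighted Sobolev norms. On the line $\im\zeta=\beta$ we then apply the Fourier multiplier
$$\frac1{ij+\xi\cdot\xi}\Big(1-\frac{\xi\otimes\xi}{\xi\cdot\xi}\Big),\qquad\xi=(\kappa j,0,\zeta),\quad j\ne0.$$
On this line $\re(\xi\cdot\xi)\ge c(j^2+|\zeta|^2)$. Finally, we remove the normal trace by adding a field $D\sum_{j\neq0}c_je^{ij\sigma-\kappa|j|z}$, which only changes the pressure. The resulting operator $\mathcal S:\mathcal Y^s\to\mathcal Y^{s+2}$ is bounded and smooth in $\kappa$ for every $s\ge0$, and $p\in\mathcal Y^{s+1}$.

2. \emph{The nonlinear wave and its flux.} Let $m=\sqrt{\kappa^2+i}$ and $f=e^{-\kappa z}-e^{-mz}$. The field $U_*=\re\big((f',0,-i\kappa f)e^{i\sigma}\big)$ solves \eqref{eq:cell} with $R=0$. For small $\eta$, the implicit function theorem in $\mathcal Y^2$ gives a solution $U=\eta U_*+O(\eta^2)$ of
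$$U=\eta U_*-\mathcal S\big((U\cdot D)U\big),$$
and $U_2=0$. The right-hand side gains one derivative. Hence $U$ is a smooth function of $(\eta,\kappa)$ with values in every $\mathcal Y^s$. In the same way, for small $\eta$ and any $R\in\bigcap_s\mathcal Y^s$, we can solve
\begin{equation}\label{eq:lincell}
\hat U=-\mathcal S\big(R+(U\cdot D)\hat U+(\hat U\cdot D)U\big).
\end{equation}

The mean of the first equation for $U$ gives $\partial_z\langle U_1\rangle=\langle U_1U_3\rangle$. Thus the flux is
$$J=\int_0^\infty\langle U_1\rangle dz=-\int_0^\infty z\langle U_1U_3\rangle dz=\frac{\kappa\eta^2}2\int_0^\infty z\im(f'\overline f)\,dz+O(\eta^3).$$
A direct computation gives
$$\int_0^\infty z\im(f'\overline f)\,dz=\re\frac1{(m+\kappa)^3}-\frac{\im m}{4(\re m)^2},$$
which tends to $-3/(2\sqrt2)$ as $\kappa\to0$. So this integral is negative on some interval $(0,\kappa_0]$, to which we restrict $\kappa$. For small $\eta$, we can then use $s=\eta\sqrt{-J/(\kappa\eta^2)}$ as a smooth parameter in place of $\eta$. With this parameter, $J=-\kappa s^2$.

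Any smooth exponentially decaying field with $D\cdot U=0$ and $U_3|_{z=0}=0$ equals $D\times\Psi$, where
$$\Psi=\Big(-\int_z^\infty\langle U_2\rangle,\ \int_z^\infty U_1,\ -\kappa^{-1}\partial_\sigma^{-1}(U_2-\langle U_2\rangle)\Big).$$
At $z=0$, the first two components of $\Psi$ do not depend on $\sigma$.

3. \emph{The layer.} Let $\psi$ be a smooth function on a small patch $O\subset\Gamma'$, with $0<|\nabla_\Gamma\psi|<\kappa_0/2$, and let $\chi\in C_c^\infty(O)$. We first take $F_*=E$, and we show that
$$Z=\dv_\Gamma(\chi^2\nabla_\Gamma\psi)\,n$$
is generated by $F$. Let $u$ be the solution for $g+\alpha^2Z$, with $\sup|\alpha|$ small. Extend $\psi$ and $\chi$ to a thin collar, constantly along the normals. At each point $x$ we use the frame $e_1=\nabla\psi/|\nabla\psi|$, $e_2=n\times e_1$, $e_3=n$, and the wave $U$ with parameters $\kappa=|\nabla\psi(x)|$ and $s=\alpha(t)\chi(x)$. With $\hat\Psi$ associated with $\hat U$, we set
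$$v^\eps=\curl\Big\{\rho(d)\,(\Psi+\eps\hat\Psi)\Big(t,x,\frac t{\eps^2}+\frac{\psi}\eps,\frac d\eps\Big)\Big\}.$$
Then $v^\eps=\eps^{-1}U+\curl_x\Psi+\hat U+O_b(\eps)$.

On such functions, $\nabla$ acts as $\eps^{-1}D+\nabla_x$, and $\partial_t$ acts as $\eps^{-2}\partial_\sigma+\partial_t$. Modulo gradients, the term of order $\eps^{-3}$ in $\mathcal N(u+v^\eps)$ vanishes. In the term of order $\eps^{-2}$, we replace $u(t,x)$ by $u(t,\pi x)$, with an error $O_b(\eps^{-1})$. This term is then the linearized cell operator applied to $\hat U$, plus a field $R\in\bigcap_s\mathcal Y^s$. The field $R$ is smooth in $(t,x)$, is supported in the support of $\alpha\chi$, and depends on $u$ only through $u|_O$. We choose $\hat U$ by \eqref{eq:lincell} and obtain $\mathcal N(u+v^\eps)=O_b(\eps^{-1})$.

The normal trace of a curl depends only on the tangential trace of the potential. Hence, in $C^3$,
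$$v^\eps\cdot n|_\Gamma=\dv_\Gamma(Je_1)+O(\eps)=-\alpha^2Z\cdot n+O(\eps),$$
where the error does not oscillate. We also have $|v^\eps|\le C\sup|\alpha|\,\eps^{-1}e^{-\beta d/\eps}+C_1$, with $C$ independent of $g$. Lemma \ref{lemstab} applies with $\Theta^\eps=0$ and $g^\eps=g+(v^\eps|_\Gamma)_{\tan}$.

If $F_*=E^o_S$ or $E^o$, then $x\mapsto-x$ preserves a collar of $\Gamma'$. It has no fixed point on $\Gamma'$, since it would reverse the inward normal there. We take $O$ disjoint from $-O$, and we add $-Z(-x)$ to $Z$ and $-v^\eps(t,-x)$ to $v^\eps$. Since $u|_{\Gamma'}$ is odd, the same estimates hold near $-O$, and the added control is odd.

4. A normal field of $F_*$ on $\Gamma'$ has the form $(\dv_\Gamma X)n$, with $X$ tangential, and odd in the odd cases. By a partition of unity and local coordinates, $X$ is a finite sum of fields $\chi^2\nabla_\Gamma\psi$ as above, or of their odd extensions. The signs are absorbed in $\psi$. Since the generated fields form a convex cone, the proof is complete.
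\end{proof}

\section{Approximate controllability}\label{sec3}

We now state and prove the main result.

\begin{theorem}\label{thmain}
Let $\Omega$ be as in Section \ref{sec1}, and let $\nu>0$, $T>0$ and $u_0\in V$. Consider the set of states $u(T)$, where $u$ is a strong solution of \eqref{eq:NS} on $[0,T]$ for some $\omega\in C_c^\infty((0,T);\R^3)$.
\begin{enumerate}
\item If $\Omega\ne-\Omega$, this set is dense in $V$.
\item If $\Omega=-\Omega$ and $u_0$ is odd, its closure is the space $V^o$ of odd fields in $V$.
\end{enumerate}
In particular, \eqref{eq:NS} is approximately controllable at time $T$ if and only if $\Omega\neq-\Omega$.
\end{theorem}

\begin{remark}
Let $\Omega\ne-\Omega$.
\begin{enumerate}
\item Small data in $V$ have global strong solutions. Hence, for every $u_0\in V$, a suitable rotation of the sphere during an arbitrarily short time makes the solution global, smooth for $t>0$ and exponentially decaying.
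\item If $u_0\in H$, we can follow a free Leray-Hopf solution until a time at which it belongs to $V$, and then apply the theorem.
\item For a homogeneous ball, $\omega$ and $u$ determine the torque that must be applied to it. This torque may therefore be taken as the control.
\end{enumerate}
\end{remark}

The closure in question is $\RR(E_{\rm rot})$. So the theorem follows from the next two propositions.

\begin{proposition}\label{propfull}
We have $\RR(E)=V$. If $\Omega=-\Omega$ and $u_0$ is odd, then $\RR(E^o)=V^o$.
\end{proposition}

This is an application of Coron's return method \cite{Co} in the case of controls on the whole boundary, compare \cite{FI}. We include a proof which respects the symmetry. As in \cite{HLZ,LLWZ}, we transport a one-form.

\begin{proof}
We first show that any $a_0\in V$ can be steered to a state of $V$ close to any $a_1\in V$, in some arbitrarily short time, by a strong solution with zero fluxes. After a short free evolution, $a_0$ is smooth. By density we may assume that $a_1$ is smooth. We extend both to divergence free fields in $C_c^\infty(\R^3)$.

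Let $\xi\in C_c^\infty(\R^3)$ be odd and divergence free, and equal to $(x_1,x_2,-2x_3)$ on a ball containing $\overline\Omega$. No complete orbit of $\xi$, except possibly $\{0\}$, is contained in $\overline\Omega$. Let $\chi\in C_c^\infty(\R^3)$ be even and equal to one near zero. For small $\varrho>0$, put $c=(1-\chi(\cdot/\varrho))(a_1-a_0)$. Let $X_s$, $0\le s\le1$, be the flow of $\vartheta=\beta'(s)\xi$, where $\beta\in C_c^\infty(0,1)$, so that $X_1$ is the identity. We let $\beta$ take large values of both signs. By compactness, the support of $c$ is then covered by finitely many open sets $O_j$ such that $X_s(O_j)\cap\overline\Omega=\emptyset$ for $s$ in an open interval $I_j\subset(0,1)$.

Let $\psi_j$ be a subordinate partition of unity. Let $\beta_j$ increase from $0$ to $1$, with $\beta_j'\in C_c^\infty(I_j)$. Define $m$ by
$$DX_s(y)^T\,m(s,X_s(y))=a_0(y)+\sum_j\beta_j(s)\psi_j(y)c(y).$$
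Then $f=\partial_sm+(\vartheta\cdot\nabla)m+(D\vartheta)^Tm$ vanishes in $\Omega$. The operator in this formula maps gradients to gradients. Hence the Leray projection $v^0$ of $m$ on $\R^3$ solves, for $\delta=0$,
$$\partial_sv+(\vartheta\cdot\nabla)v+(D\vartheta)^Tv+\delta\big((v\cdot\nabla)v-\Delta v\big)+\nabla q=f,\qquad\dv v=0,$$
with $v(0)=a_0$. Moreover $\|v^0(1)-a_1\|_{H^1}=O(\varrho^{1/2})$. For small $\delta>0$, the $H^3(\R^3)$ energy estimate for $v-v^0$ gives a solution $v^\delta$ on $[0,1]$ with $\|v^\delta-v^0\|_{H^3}=O(\delta)$. In $\Omega$, the field $\vartheta$ is a harmonic gradient. Therefore
$$u(t)=\delta^{-1}\vartheta(t/\delta)+v^\delta(t/\delta)$$
is a strong solution in $\Omega$ on $[0,\delta]$. Its fluxes vanish, because it is divergence free on $\R^3$.

The error $e=v^\delta(1)-a_1$ is as small as we wish in $H^1(\R^3)$. Let $\bar u$ be the free solution starting from $a_1$, on a short interval $[0,t_*]$. We apply item 2 of Lemma \ref{lemstd} to $\bar u+(1-t/t_*)e^{t\Delta}e$. This continues $u$ to a state of $V$ close to $a_1$, and proves the claim.

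To end at time $T$, we first choose a trajectory on $[T/2,T]$ which waits at rest and then goes close to the target. By Lemma \ref{lemstd}, its boundary values do the same for all small states of $V$. We then steer $u_0$ to a sufficiently small state before time $T/2$, and wait. Item 3 of Lemma \ref{lemstd} gives $\RR(E)=V$. In the odd case we take odd extensions and replace $m$ by its odd part, which gives $V^o\subset\RR(E^o)$. The opposite inclusion follows from uniqueness, as in \eqref{eq:obst}.
\end{proof}

\begin{proposition}\label{propsat}
If $\Omega\ne-\Omega$, then $\RR(E_{\rm rot})=\RR(E)$. If $\Omega=-\Omega$, then $\RR(E_{\rm rot})=\RR(E^o)$.
\end{proposition}

The proof requires four lemmas. We write $Q(X+Y)=Q(X)+Q(Y)-\frac14b(X,Y)$, where
$$b(X,Y)=\nabla_XY+\nabla_YX+2X\dv_\Gamma Y+2Y\dv_\Gamma X.$$

\begin{lemma}\label{lemsphere}
We have $\RR(E_{\rm rot})=\RR(E_S^o)$.
\end{lemma}
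\begin{proof}
We use Lemma \ref{lemcone} with $F=E_{\rm rot}$ and $F_*=E^o_S$. Let $G\subset L$ be a finite-dimensional space of tangential fields on $S$ which is invariant under $SO(3)$. Let $(X_j)$ be an $L^2$-orthonormal basis of $G$. The tangential field $\sum_jQ(X_j)$ does not depend on this basis. It is therefore invariant under all rotations, and so it is zero. By Lemma \ref{lemstream}, both $Q(X_1)$ and $-Q(X_1)=\sum_{j>1}Q(X_j)$ belong to $K$. Hence
\begin{equation}\label{eq:GG}
Q(G)\subset L\quad\text{and}\quad b(G,G)\subset L.
\end{equation}

For $l\ge1$, let $Y$ range over the spherical harmonics of degree $l$. Put $G_l=\{x\times\nabla_\Gamma Y\}$ for odd $l$, and $G_l=\{\nabla_\Gamma Y\}$ for even $l$. The complexifications of these spaces are irreducible, and the sum of the $G_l$ is dense in the odd tangential fields. Also $G_1=E_{\rm rot}$.

Let $\zeta=x_1+ix_2$, $p=\nabla_\Gamma\zeta$ and $q=x\times p$. Then
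$$p\cdot p=-\zeta^2,\quad p\cdot q=0,\quad\nabla_Xp=-\zeta X,\quad\nabla_Xq=-\zeta\,x\times X.$$
In particular $\dv_\Gamma p=-2\zeta$ and $\dv_\Gamma q=0$. Extending $b$ bilinearly, we find
$$b(q,\zeta^{l-1}q)=2\zeta^lp,\qquad b(q,\zeta^{l-1}p)=-2(l+2)\zeta^lq.$$
Since $\zeta^l$ is a spherical harmonic of degree $l$, the complex span of $b(G_1,G_l)$ contains a nonzero element of $G_{l+1}\otimes\mathbb C$. This span is invariant, so it contains $G_{l+1}$. By \eqref{eq:GG} with $G=G_1+G_l$ and induction, $L$ contains all odd tangential fields on $S$. Lemma \ref{lempump} then gives $L=E_S^o$.
\end{proof}

For an even function $h$ of mean zero on $S$, we define
$$\As(h)=\tfrac12\nabla_\Gamma\big(\phi_h(x)-\phi_h(-x)\big),\qquad x\in S.$$
This is an even tangential field, and $\nabla\phi_h-\As(h)$ is odd on $S$. The next lemma shows that $\As$ detects any asymmetry of the container. Its last part uses singular solutions, in the manner of Isakov \cite{Is}.

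\begin{lemma}\label{lemasym}
The field $\As(h)$ is real analytic, and $\|\As(h)\|_{C^m}\le C_m\|h\|_{H^{-m}}$ for every $m$. If $\Omega\ne-\Omega$, then $\As\ne0$.
\end{lemma}
\begin{proof}
Let $\Sigma\subset\Omega$ be a thin shell bounded by $S$ and a concentric sphere $S'\subset\Omega$. The function $\varphi(x)=\phi_h(x)-\phi_h(-x)$ is harmonic in $\Sigma$, and $\partial_n\varphi=0$ on $S$. Its component of degree $l$ has the radial factor $((l+1)r^l+lr^{-l-1})/(2l+1)$, which grows geometrically with $l$ on $S'$. So on $S$ this component has norm at most $Ce^{-cl}\|\varphi\|_{L^2(S')}$. The Neumann function of $\Omega$ is smooth on $S'\times S$, hence $\|\varphi\|_{L^2(S')}\le C_m\|h\|_{H^{-m}}$. This proves the first two assertions.

Now assume that $\As=0$. Let $G$ be the component of $\Omega\cap(-\Omega)$ which contains $\Sigma$, so that $G=-G$. For every $h$, the odd function $\varphi$ is constant on $S$. Its Cauchy data therefore vanish, and $\varphi=0$ in $G$. For $x\in G$, let $N_x$ solve
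$$-\Delta N_x=\delta_x-\delta_{-x}\ \text{ in }\Omega,\qquad\partial_nN_x=0\ \text{ on }\Gamma.$$
Green's formula gives $\int_ShN_x=0$ for all even $h$ of mean zero. After adding a constant, $N_x$ is thus odd on $S$. The function $N_x(y)+N_x(-y)$ is harmonic in $G$, since the sources cancel, and it has zero Cauchy data on $S$. Hence $N_x$ is odd in $G$.

Suppose that $G\ne\Omega$, and take $y_0\in\Omega\cap\partial G$. Then $y_1=-y_0$ belongs to $\Gamma\cap\partial G$ and to $-\Omega$. The intersection $\Omega'$ of $\Omega$ with a small ball about $y_1$ is connected, lies in $-\Omega$ and meets $G$. So $\Omega'\subset G$. Take $x=-y_1-s\,n(y_1)\in G$, and let $s\to0^+$. The gradients $\nabla N_x$ are bounded in $L^1(\Omega)$, because the sources are bounded measures. By interior estimates, the gradient of $N_x(y)-(4\pi|y-x|)^{-1}$ is bounded near $y_0$, uniformly in $s$. By oddness, the gradient of $N_x(y)+(4\pi|y+x|)^{-1}$ is bounded in $\Omega'$ near $y_1$. But its normal component at $y_1$ has modulus $(4\pi s^2)^{-1}$, a contradiction. Thus $\Omega=G=-\Omega$.
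\end{proof}

\begin{lemma}\label{lembreak}
Let $\Omega\ne-\Omega$, $F=E_S^o$ and $F_*=E$. Then the space $L$ of Lemma \ref{lemcone} contains every field of $E$ which vanishes on $W$.
\end{lemma}
\begin{proof}
1. Let $h$ be real, even and of mean zero. We apply Lemma \ref{lemsuction} to the constant family $Y=\nabla\phi_h-\As(h)\in F$. By \eqref{eq:P}, $P(Y)=-h\As(h)/(2\sqrt2)$. Hence
\begin{equation}\label{eq:onesign}
-h\As(h)\in K.
\end{equation}
This gives only one sign. We recover the other from the smoothing property of $\As$.

By Lemma \ref{lemasym}, we can fix a real $h_0$ with $X_0=\As(h_0)\ne0$. Let $k$ be real, even and of mean zero, and let $s>0$. With $h=sh_0\mp k/s$, \eqref{eq:onesign} reads
\begin{equation}\label{eq:almost}
\pm kX_0\pm h_0\As(k)-s^2h_0X_0-s^{-2}k\As(k)\in K.
\end{equation}

2. Let $\chi$ and $\psi$ be smooth, real and even on $S$, with $\nabla_\Gamma\psi\ne0$ on the support of $\chi$. Let $h_\lambda$ be $\chi e^{i\lambda\psi}$ minus its mean. By integration by parts and Lemma \ref{lemasym}, this mean and $\As(h_\lambda)$ are $O(\lambda^{-\infty})$. Therefore
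$$Y_\lambda=\nabla\phi_{h_\lambda}-\As(h_\lambda)+2\mu h_\lambda X_0\quad\text{satisfies}\quad P(Y_\lambda)=\chi^2X_0+O(\lambda^{-\infty}).$$
Let $g+\alpha^2\chi^2X_0$ be regular, and let $\eps=\lambda^{-M}$ be given by Lemma \ref{lemsuction}. We have
$$\eps^{-1/2}\alpha\re(e^{i\tau}Y_\lambda)=f_\lambda+\beta_1(t)k_1X_0+\beta_2(t)k_2X_0,$$
where $f_\lambda\in\G(F)$ and $k_1+ik_2=h_\lambda$. The functions $\beta_j$ are supported in the support of $\alpha$, and their $C^3$ norms are bounded by a power of $\lambda$.

We split each $\beta_jk_jX_0$ by \eqref{eq:squares}. We then replace $\pm k_jX_0$ by the field in \eqref{eq:almost}, with $k=k_j$ and $s=\lambda^{-M'}$. Since $\As(k_j)=O(\lambda^{-\infty})$, the total change $r_\lambda$ is $O(\eps)$ in $C^3$ if $M'$ is large. By Lemma \ref{lemsuction}, $\Phi(g+\alpha^2\chi^2X_0)$ is thus a limit of states
$$\Phi\Big(g+f_\lambda+\sum_{j=1}^4\alpha_{j,\lambda}^2Z_{j,\lambda}\Big),\qquad Z_{j,\lambda}\in K.$$
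For each fixed $\lambda$, Definition \ref{defgen} lets us replace the last four terms by controls in $\G(F)$. Hence $\chi^2X_0\in K$. The same argument applies to $-h_0$, so $\chi^2X_0\in L$. Every even function is a linear combination of such functions $\chi^2$, supported in pairs of small antipodal caps. Thus $X_0$ belongs to
$$\mathcal M=\{X\text{ even and tangential on }S:\ fX\in L\text{ for all even }f\in C^\infty(S)\}.$$

3. Let $X\in L$ and $Y\in F$ be tangential. Since $Q(Y)\in F$, Lemma \ref{lemstream} shows that $Q(sX\pm Y/s)-s^{-2}Q(Y)\in K$. Letting $s\to0$, we get $b(Y,X)\in L$. Now let $X\in\mathcal M$ and let $f$ be even. Writing $Xf=X\cdot\nabla_\Gamma f$, we have
\begin{align*}
b(fY,X)&=f\,b(Y,X)+(Xf)Y+2(Yf)X,\\
b(Y,fX)&=f\,b(Y,X)+2(Xf)Y+(Yf)X.
\end{align*}
The left-hand sides belong to $L$. So does $(Yf)X$, because $Yf$ is even. Hence $f\,b(Y,X)$ and $(Xf)Y$ belong to $L$. These fields are even, and $f$ and $Y$ are arbitrary, so
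\begin{equation}\label{eq:module}
b(Y,X)\in\mathcal M\quad\text{and}\quad(Xf)Y\in\mathcal M.
\end{equation}

4. Fix $y\in S$. Since $X_0$ is analytic and nonzero, it vanishes at $y$ to finite order. Choose $X\in\mathcal M$ with the least order of vanishing $m$ at $y$. Suppose that $m\ge1$, and let $X_m$ be the leading homogeneous part of $X$ in normal coordinates. The part of degree $m-1$ of $b(Y,X)$ is
$$\partial_aX_m+2a\dv X_m,\qquad a=Y(y).$$
By \eqref{eq:module} and minimality, it vanishes for every $a\in\R^2$. Taking the trace in $a$ gives $5\dv X_m=0$. Then $\partial_aX_m=0$ for all $a$, which is impossible. So $X(y)\ne0$.

The fields $(Xf)Y\in\mathcal M$ now take every tangential value at $y$. Two of them form a frame near $y$, and hence near $-y$. By an even partition of unity, $\mathcal M$ contains all even tangential fields. Thus $L$ contains all tangential fields on $S$, and Lemma \ref{lempump} provides the normal ones.
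\end{proof}

\begin{lemma}\label{lemwalls}
Let $F_*=E$ or $E^o$. If the space $L$ of Lemma \ref{lemcone} contains every field of $F_*$ which vanishes on $W$, then $L=F_*$.
\end{lemma}
\begin{proof}
We may assume that $W\ne\emptyset$. We first take $F_*=E$.

The functions $\phi_h|_W+{\rm const}$ are dense in $C^\infty(W)$. Indeed, let a distribution $\Upsilon$ on $W$ annihilate them. Let $\varphi$ be harmonic, with $\partial_n\varphi=\Upsilon$ on $W$ and $\partial_n\varphi=0$ on $S$. By Green's formula, $\varphi$ is constant on $S$. By unique continuation it is constant in $\Omega$, and $\Upsilon=0$. Since $K$ is closed, item 2 of Lemma \ref{lemstream} gives $Q(\nabla_\Gamma f)\in K$ for all $f\in C^\infty(W)$.

If $\gamma$ is the metric of $W$, then
\begin{equation}\label{eq:stress}
Q(\nabla_\Gamma f)=-\tfrac14\dv_\Gamma\big(2\Xi-\tfrac12(\operatorname{tr}\Xi)\gamma\big),\qquad\Xi=df\otimes df.
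\end{equation}
By Nash's embedding theorem \cite{Na}, every smooth positive definite symmetric tensor on $W$ is a finite sum of tensors $df\otimes df$. Adding a constant multiple of $\gamma$ to $\Xi$ does not change the right-hand side of \eqref{eq:stress}. The map $\Xi\mapsto2\Xi-\frac12(\operatorname{tr}\Xi)\gamma$ is bijective. Hence $L$ contains the divergence of every symmetric tensor. The divergence of the symmetrized gradient is an elliptic self-adjoint operator, whose kernel is the finite-dimensional space of Killing fields of $W$. So $L$ contains all tangential fields on $W$ which are orthogonal to the Killing fields.

Next, let $\chi$ be supported in a small patch on which $k=\nabla_\Gamma\psi\ne0$, and put $X_\lambda=\chi e^{i\lambda\psi}(k+i\,n\times k)$. Then
$$Q(\re X_\lambda)+Q(\im X_\lambda)=-\tfrac\lambda4\chi^2|k|^2\,n\times k+\text{a field independent of }\lambda.$$
The projection of $X_\lambda$ on the Killing fields is $O(\lambda^{-\infty})$. We subtract it, apply item 1 of Lemma \ref{lemstream}, divide by $\lambda$ and let $\lambda\to\infty$. Doing the same for $-\psi$, we get $\chi^2|k|^2\,n\times k\in L$. These fields span all tangential fields on $W$, and Lemma \ref{lempump} gives the normal ones.

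If $F_*=E^o$, we take even parts in the density argument, apply Nash's theorem on the smooth quotient of $W$ by $x\mapsto-x$, and replace $X_\lambda$ by its odd extension. The rest of the argument is unchanged.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propsat}]
By Lemma \ref{lemsphere}, $\RR(E_{\rm rot})=\RR(E^o_S)$. We now take $F=E_S^o$ in Lemma \ref{lemcone}. If $\Omega\ne-\Omega$, we choose $F_*=E$, and Lemmas \ref{lembreak} and \ref{lemwalls} give $L=E$. If $\Omega=-\Omega$, we choose $F_*=E^o$, and Lemma \ref{lemwalls} gives $L=E^o$. In both cases the result follows from $\RR(L)=\RR(E_S^o)$.
\end{proof}

\end{document}
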